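\documentclass[12pt, leqno, a4paper]{article}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\enddemo{\hfill$\Box$\par\medskip}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
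\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bD}{\mathbb D}
\newcommand{\bK}{\mathbb K}\newcommand{\bQ}{\mathbb Q}\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}\newcommand{\bW}{\mathbb W}\newcommand{\bZ}{\mathbb Z}
\newcommand{\Fq}{{\mathbb F_q}}\newcommand{\fN}{\mathfrak N}
\newcommand{\ta}{{}^{\tau}}\newcommand{\noi}{\noindent}

\begin{document}

\title{Chow groups and $K$-groups of Drinfeld--Stuhler modular varieties of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Drinfeld's modular varieties for $\GL_d$ over a global function field \cite{Dr}, and those attached by Laumon, Rapoport and Stuhler to inner forms of $\GL_d$ \cite{LRS}, owe their importance to the fact that their $\ell$-adic cohomology is governed by automorphic forms. Spie{\ss} \cite{Sp} has extended the construction to hereditary orders in arbitrary central simple algebras. Here we are concerned with the Chow groups and $K$-groups of these varieties. For $d=3$ we show that automorphic forms also govern the Hecke correspondences modulo rational equivalence. From this we deduce new cases of conjectures of Parshin, Bass, Beilinson and Bloch.

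For a smooth projective variety $V$ over $\Fq$ one expects the following.
\begin{itemize}
\item[(P)] (Parshin) The group $K_m(V)$ is torsion for every $m>0$.
\item[(B)] (Bass, Beilinson) The Chow groups of $V$ are finitely generated, and every numerically trivial class in them is torsion.
\end{itemize}
Statement (P) is known for curves \cite{Ha} and (B) for surfaces \cite{KS}. The first open cases are therefore (P) for surfaces and (B) for threefolds. Soul\'e \cite{So} treated them for varieties built from curves, and Kahn \cite{Ka} treated all varieties of abelian type which satisfy the Tate conjecture (see also \cite{Ge}). These proofs rest on a relation between the motive of $V$ and motives of curves. No such relation is known in general for the varieties below, whose cohomology contains the Galois representations of cusp forms on $\GL_3$.

Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\Fq$, and let $\infty$ be a closed point. Let $A$ be a central simple $F$-algebra of dimension $9$ and $\cA$ a locally principal hereditary order in $A$ which has index $3$ at $\infty$. The moduli space $\Ell^{\infty}_{\cA,I}$ of $\cA$-elliptic sheaves with level-$I$-structure is a threefold over $\Fq$, fibred over $X-I$. We impose no condition on $A$, on $I$, on $\deg(\infty)$ or on the characteristic. A fibre over a closed point outside $I$ and the discriminant of $\cA$ will be called {\it good}. Our main results are as follows (Theorems \ref{parshin} and \ref{bass}, Corollary \ref{bloch}).

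\begin{itemize}
\item[(1)] {\it Every smooth projective model of a good fibre of $\Ell^{\infty}_{\cA,I}$ satisfies} (P).
\item[(2)] {\it Every smooth projective model of the threefold $\Ell^{\infty}_{\cA,I}$ satisfies} (B).
\item[(3)] {\it For every smooth projective model of a component of the generic fibre, the Chow group of zero-cycles is finitely generated and the Albanese kernel is finite.}
\end{itemize}
Statement (3) is the conjecture of Bloch and Beilinson for these surfaces over a global field (compare \cite{Be}). If $A$ is a division algebra split at $\infty$, then (1) and (3) apply directly to the projective surfaces of \cite{LRS}. The case $A=M_3(F)$ contains the moduli spaces of Drinfeld modules of rank $3$. For example, put $\phi_T=\vartheta+g_1\tau+g_2\tau^2+g_3\tau^3$ and let $\mathfrak n\in\Fq[T]$ be non-constant. Then (2) holds for the components of the hypersurface
\[
\{(\vartheta,g_1,g_2,g_3)\mid \phi_{\mathfrak n}(1)=0,\ g_3\,\mathfrak n(\vartheta)\ne0\},
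\]
and (1) holds for the surfaces obtained by fixing $\vartheta$.

The proof runs as follows. Call a correspondence on a variety $Y$ {\it negligible} if it is rationally trivial on $Y'\times Y'$ for some dense open $Y'\subseteq Y$. The unit group of an adelic algebra $\bD$ acts on the tower of moduli spaces. This algebra does not come from an algebra over $F$, since its local invariants add up to $\frac13$. Nevertheless it has a Poisson summation formula, in which the rational points are replaced by Hecke correspondences and equality holds up to negligible correspondences (Theorem \ref{poisson}). The reason is that homomorphisms between elliptic sheaves are the solutions of a Frobenius-linear system of equations. By the method of Godement and Jacquet, every irreducible representation on which the negligible Hecke operators vanish has entire twisted $L$-functions with the usual functional equations. For $d=3$ the converse theorem shows that it is cuspidal automorphic. Lafforgue's theorem then leads to a polynomial $P$, with roots of controlled absolute value, such that $P(\Frob)$ is negligible. This implies (1)--(3) by arguments which go back to Soul\'e \cite{So} and to Bloch and Srinivas \cite{BS}.

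The closest predecessor of our Poisson formula is the modularity theorem for special cycles on Hermitian shtukas, proved by Feng, Yun and Zhang in cohomology \cite{FYZ} and by Feng and Khan in Chow groups \cite{FK}. The idea of a Fourier duality for such cycles is theirs. We need it for pairs of elliptic sheaves with arbitrary level, and we give an independent and elementary proof. The variant with two independent zeros (Theorem \ref{stickelberger}) is modelled on the Stickelberger relation in rank one (compare \cite{An}).

Section \ref{sec:cycles} contains the intersection theory. In section \ref{sec:hecke} we establish the relations between Hecke correspondences and Frobenius, for any odd prime $d$. Section \ref{sec:three} treats $d=3$ and contains the main results. We have no a priori bound on our Hecke eigenvalues, so we need the converse theorem of Jacquet, Piatetski-Shapiro and Shalika for Euler products which are only formal. This is supplied in the appendix.

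\paragraph{Notation}
A variety is a reduced quasiprojective scheme of pure dimension over a field. Unless stated otherwise, cycles have coefficients in $\bQ$ or $\bC$. For an $\Fq$-scheme $S$ we write $\Frob=\Frob_S$ for the $q$-Frobenius and $\cV^{(q)}=\Frob_S^*\cV$. For a sheaf $\cE$ on $X\times S$ we put $\ta\cE=(\mathrm{id}\times\Frob_S)^*\cE$. The adele ring of $F$ is $\bA$. For a closed point $v$ of $X$ we denote by $\cO_v$ the completed local ring and by $\varpi_v$ a prime element, and we put $q_v=q^{\deg v}$. We fix a non-trivial character $\psi_0$ of $\Fq$. For a function $f$ on a group, $f^\vee(g)=f(g^{-1})$.

\tableofcontents

\section{Cycles and Frobenius-linear equations}\label{sec:cycles}

\subsection{Negligible correspondences}

Let $Y_1,Y_2$ be varieties of dimension $n>0$ over a field. By a {\it correspondence} we mean an $n$-cycle $\Gamma$ on $Y_1\times Y_2$.

\begin{definition}
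The correspondence $\Gamma$ is negligible if it is rationally equivalent to zero on $Y_1'\times Y_2'$ for some dense open subsets $Y_i'\subseteq Y_i$.
\end{definition}

Components which fail to dominate one of the factors are negligible. So, up to negligible correspondences, $\Gamma$ is determined by its fibres $\Gamma(y)$ over the geometric generic points $y$ of $Y_2$. These are zero-cycles on $Y_1$, and we shall describe and compose correspondences in terms of them. For example, let $\sigma:Y\to Y$ be finite and surjective and let $P=\sum p_ju^j$ be a polynomial. Then $P(\sigma)$ is the correspondence $y\mapsto\sum p_j[\sigma^jy]$.

\begin{lemma}\label{negl}
(a) Let $f_1,f_2$ be morphisms which become finite, flat and surjective after restriction to dense open subsets. Direct and inverse image along $f_1\times f_2$ preserve negligibility. So does composition with a correspondence whose components dominate both factors. Negligibility may be tested after a finite extension of the ground field.

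\noi (b) Let $Y$ be smooth and quasiprojective over a discrete valuation ring. The specialization of a negligible correspondence on the generic fibre is negligible.
\end{lemma}

{\em Proof.} (a) The preimages under $f_i$ of dense open sets are cofinal among all dense open sets. Moreover, finite flat direct and inverse images respect rational equivalence. Composition with an irreducible correspondence is an inverse image followed by a direct image. The last assertion follows by taking a direct image.

(b) Suppose that $\Gamma$ is rationally trivial on $Y'\times Y'$. Let $D\subseteq Y$ be the closure of the complement of $Y'$ in the generic fibre. Then $D$ contains no component of the special fibre. Now apply the specialization map (\cite{Fu}, 20.3) to $(Y-D)\times(Y-D)$.\enddemo

\subsection{A duality for Frobenius-linear equations}\label{sec:duality}

Let $B$ be a smooth variety over a field containing $\Fq$. Let $\cV,\cW$ be vector bundles on $B$ of ranks $h$ and $h+r$, where $r>0$, with total spaces $\bV,\bW$. Suppose we are given linear maps
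\[
a:\cV\to\cW,\qquad b:\cV^{(q)}\to\cW,\qquad \ell:\cW\to\cO_B
\]
such that $b$ is injective on every fibre and
\begin{equation}\label{eq:ell}
\ell\circ b=(\ell\circ a)^{(q)}.
\end{equation}
Define $\wp:\bV\to\bW$ by $\wp(v)=a(v)-b(v^{(q)})$. This morphism is finite, because its composition with a local left inverse of $b$ has the form $v\mapsto Cv-v^{(q)}$. We have
\[
\ell(\wp(v))=\ell a(v)-\ell a(v)^q.
\]
Hence $Z=\wp^{-1}(0)$ is the disjoint union of the subschemes $Z_c$, $c\in\Fq$, on which $\ell a(v)=c$. Let $z_c\in\CH^r(B)$ be the direct image of the part of the refined class $0^![\bV]$ which lies on $Z_c$. Put
\[
\Theta=\sum_{c\in\Fq}\psi_0(c)\,z_c .
\]

\begin{proposition}\label{duality}
Let $Z'\subseteq B$ be the zero scheme of $\ell$. Every component of $Z'$ has codimension $\le r$.

\noi (a) If $Z'=\emptyset$ then $\Theta=0$.

\noi (b) If $Z'=B$ then $\Theta=q^hc_r(\cW/b\cV^{(q)})$.

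\noi (c) If $Z'$ is smooth of codimension $r$ then $\Theta=(-1)^rq^h[Z']$.
\end{proposition}

{\em Proof.} Let $\widetilde\bW$ be the \'etale covering of $\bW$ consisting of the pairs $(w,c)$ with $\ell(w)=c-c^q$. The map $\widetilde\wp=(\wp,\ell a):\bV\to\widetilde\bW$ is finite. We have $z_c=s_c^*\widetilde\wp_*[\bV]$, where $s_c$ is the section $(0,c)$. Since $\bV$ is flat over $B$, the classes $z_c$ commute with pull-back to any other smooth variety.

(a) If $\ell$ vanishes nowhere, then $\widetilde\bW$ is an affine bundle over $B\times\bA^1$. So $\CH^*(B)\to\CH^*(\widetilde\bW)$ is bijective and all the maps $s_c^*$ coincide. Thus $z_c$ is independent of $c$, and $\Theta=0$.

(b) Here $\Theta=0^*\wp_*[\bV]$. Using the family $\lambda a$ over $B\times\bA^1$ we may replace $a$ by $0$. Then $\wp_*[\bV]$ is $q^h$ times the class of the subbundle $b\cV^{(q)}$, and the formula follows.

(c) Put $\cN=\cW/b\cV^{(q)}$. Let $\bK$ be the subscheme of the dual bundle of $\bW$ defined by (\ref{eq:ell}). The relative differential of these equations is the transpose of $b$, which is surjective. Hence $\bK\to B$ is smooth of relative dimension $r$, and its zero section has normal bundle $\cN^\vee$. The scheme $Z'$ is the inverse image of the zero section under $\ell:B\to\bK$. This gives the bound on the codimension.

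It now suffices to prove that, for the universal $\ell$ over $\bK$,
\begin{equation}\label{eq:univ}
\Theta=(-1)^rq^h\,[\mbox{zero section}]\quad\mbox{in }\CH^r(\bK).
\end{equation}
We may assume that $B$ is connected. By (a), $\Theta$ vanishes off the zero section. Hence it is a multiple $\mu$ of the zero section. Restricting to the latter and using (b), we get $q^hc_r(\cN)=\mu\,c_r(\cN^\vee)$. This proves (\ref{eq:univ}) if $c_r(\cN)\ne0$.

In general, replace $B,\cV,\cW,a$ by $B\times\mathbb P^r$, $\cV(1)$, $\cW(q)$, $a\otimes x_0^{q-1}$. Then $c_r(\cN(q))\ne0$, as one sees on a fibre $\mathbb P^r$. We recover (\ref{eq:univ}) by restricting to the point $(1:0:\dots:0)$.\enddemo

\section{Hecke correspondences}\label{sec:hecke}

In this section $d$ is an odd prime, $A$ is a central simple $F$-algebra of dimension $d^2$, and $\cA$ is a locally principal hereditary order in $A$ of index $d$ at $\infty$.

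\subsection{The moduli spaces}

We recall what we need from \cite{Sp}, sections 2.6 and 4.1--4.3. Let $k$ be the extension of degree $d$ of the residue field of $\infty$. A $k$-scheme $S$ comes with a morphism $\infty_S:S\to X$. For a locally free right $\cA\boxtimes\cO_S$-module $\cE$ of rank $1$ put
\[
\cE^\flat=\ta\big(\cE(-\tfrac1d\infty_S)\big).
\]
An {\it $\cA$-elliptic sheaf} over $S$ is a pair $E=(\cE,t)$. Here $t:\cE^\flat\to\cE$ is an injective $\cA\boxtimes\cO_S$-linear map whose cokernel is a vector bundle of rank $d$ on the graph of a morphism $z:S\to X$, the {\it zero} of $E$.

For each closed point $v$ there is a standard local object $(\cM_v,\phi_v)$. It consists of a free $\cA_v\otimes_\Fq k$-module of rank $1$ and an isomorphism $\phi_v:\cM_v^\flat\to\cM_v$. Its endomorphism ring $\cD_v$ satisfies
\[
\cD_v\otimes_\Fq k=\mathrm{End}_{\cA_v\otimes k}(\cM_v).
\]
For $v\ne\infty$ the object is the trivial one and $\cD_v=\cA_v$. The ring $\cD_\infty$ is a principal order of index $d$ in the algebra of invariant $\mathrm{inv}(A_\infty)+\frac1d$. Put
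\[
D_v=\cD_v\otimes_{\cO_v} F_v,\qquad \widehat\cD=\prod_v\cD_v,\qquad \bD={\prod_v}'D_v,\qquad G=\bD^* .
\]
The invariants of the $D_v$ have non-zero sum and $d$ is prime. Hence at least one $D_v$ is a division algebra. For a divisor $L=\sum l_vv$ we write $\widehat\cD(L)=\prod\varpi_v^{-l_v}\cD_v$, and similarly for other lattices. For $g\in G$ we define $n(g)\in\bZ$ by $|\Nrd g|=q^{-n(g)}$.

From now on a {\it level} is an effective divisor $I$ whose support contains that of the discriminant of $\cA$, and in particular contains $\infty$. A level-$I$-structure on $E$, with zero disjoint from $I$, is an isomorphism $\alpha:\cM_I\otimes_k\cO_S\to\cE|_{I\times S}$ compatible with $\phi$ and $t$. The triples $(\cE,t,\alpha)$ are classified by a $k$-scheme $M_I=\coprod_{m\in\bZ}M_I^m$, where $\deg\cE=\deg\cA+dm$ on $M_I^m$. Each $M_I^m$ is quasiprojective and is smooth of relative dimension $d-1$ over $(X-I)\otimes k$. We have $M_I^0=\Ell^\infty_{\cA,I}$.

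Let $K_I\subseteq\widehat\cD^*$ be the principal congruence subgroup of level $I$. For $J\ge I$ the map $M_J\to M_I$ is an \'etale Galois covering over $X-J$ with group $K_I/K_J$.

Let $\eta$ be the generic point of $X\otimes k$. The group $G$ acts on the tower of generic fibres $M_{I,\eta}$ in the usual way (compare \cite{LRS}, sections 7 and 8). If $E$ carries trivializations $\alpha_v$ at all $v$, then $Eg$ is the modification of $E$ with lattices $\alpha_v(g_v\cM_v)$ and trivializations $\alpha_vg_v$. The element $g$ lowers $m$ by $n(g)$, and $F^*$ acts trivially. The centre $\bA^*$ acts on all of $M_I$. We fix an idele $\zeta$ of positive degree and put
\[
Y_I=M_I/\zeta^\bZ .
\]
This is a finite disjoint union of schemes $M_I^m$.

Finally, let $\sigma$ be the $k$-endomorphism of $M_I$ or $Y_I$ given by
\[
\sigma(\cE,t,\alpha)=(\cE^\flat,t^\flat,t^{-1}\alpha).
\]
It replaces $z$ by $\ta z=z\circ\Frob_S$, lowers $m$ by $1$ and commutes with $G$.

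\begin{lemma}\label{sigma}
We have $\sigma^e=\Frob^e$ on $Y_I$ for some positive multiple $e$ of $[k:\Fq]$.
\end{lemma}

{\em Proof.} Let $e_0=[k:\Fq]$. The $e_0$-th iterate of $\cE\mapsto\cE^\flat$ is $\cE\mapsto{}^{\tau^{e_0}}\cE(-\infty)$. The $e_0$-th iterate of $\phi_\infty$ is multiplication by an element of $F_\infty^*$ (\cite{Sp}, end of 2.6). So $\sigma^{e_0}$ differs from $\Frob^{e_0}$ by the action of an idele. The group $\bA^*$ acts on $Y_I$ through a finite quotient.\enddemo

\subsection{The ideal of negligible operators}

Let $\cH=C_c^\infty(G)$ be the Hecke algebra, formed with the measure for which $\vol(\widehat\cD^*)=1$. Let $\cH_I$ be the subalgebra of $K_I$-biinvariant functions. For $f\in\cH_I$ we denote by $T(f)$ the Hecke correspondence
\[
T(f)(E)=\int_Gf(g)\,[Eg]\,dg
\]
on $Y_{I,\eta}\times_\eta Y_{I,\eta}$. Its transpose is $T(f^\vee)$. If $I$ is enlarged, $T(f)$ is replaced by a non-zero multiple of its inverse image. By Lemma \ref{negl}, the following definition is therefore independent of the level.

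\begin{definition}
We denote by $\fN\subseteq\cH$ the space of all $f$ such that $T(f)$ is negligible.
\end{definition}

The space $\fN$ is the kernel of a linear map defined over $\bQ$. So it is spanned by its $\bQ$-valued elements.

\begin{lemma}\label{ideal}
The space $\fN$ is a two-sided ideal. It is stable under multiplication by $\chi\circ\Nrd$ for every character $\chi$ of $\bA^*/F^*\zeta^\bZ$.
\end{lemma}

{\em Proof.} Translating $f$ on the right or on the left transports $T(f)$ by an automorphism of the tower in the first or the second factor. So $\fN$ is stable under translations, and hence is an ideal.

Choose $I$ divisible by the conductor of $\chi$. The reduced norm attaches a line bundle $\det_\cA\cE$ to $\cE$ (\cite{Sp}, 3.2). Suppose that $E$ and $E'$ have the same zero. Then $t$ and $t'$ induce an isomorphism $\ta\cL\cong\cL$, where $\cL=\det_\cA\cE'\otimes(\det_\cA\cE)^{-1}$. The level structures give a compatible trivialization of $\cL$ along $I$. We obtain a morphism from $M_{I,\eta}\times_\eta M_{I,\eta}$ to the scheme of Frobenius fixed points of the Picard scheme with level $I$. The latter is the discrete ray class group modulo $I$. Thus we have a locally constant function $\delta$ with values in this group, and $\delta(Eg,E)$ is the class of $\Nrd g$. It follows that $T(f\cdot\chi\circ\Nrd)=\chi(\delta)\,T(f)$.\enddemo

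\subsection{Homomorphisms}

Let $L$ be a divisor on $X$. A {\it homomorphism} $E\to E'$ with poles bounded by $L$ is an $\cA\boxtimes\cO_S$-linear map $\gamma:\cE\to\cE'(L)$ such that $\gamma t=t'\gamma^\flat$. No compatibility with the level structures is required. Examples are $t':\sigma E'\to E'$, its iterates $t'_j:\sigma^jE'\to E'$, and the natural map $E'g\to E'$. The last one has poles bounded by $L$ if and only if $g\in\widehat\cD(L)$.

\begin{lemma}\label{homs}
Let $E'$ be a point of $M_{I,\eta}$ over an algebraically closed field $\Omega$, lifted to the whole tower.

\noi (a) Consider pairs consisting of a point $E\in M_I(\Omega)$ and a non-zero homomorphism $\gamma:E\to E'$ with poles bounded by $L$. Their isomorphism classes correspond bijectively to pairs
\[
j\ge0,\qquad g\in(G\cap\widehat\cD(L))/K_I ,
\]
the bijection being given by $E=(\sigma^jE')g$.

\noi (b) If $E'$ is kept constant, such a pair $(E,\gamma)$ has no non-trivial deformation over $\Omega[\epsilon]$.
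\end{lemma}

{\em Proof.} (a) Choose $v$ such that $D_v$ is a division algebra. Then $v$ divides $I$. After trivializing $E$ and $E'$ at $v$, the map $\gamma$ becomes a non-zero element of $D_v$. So $\gamma$ is generically invertible. The divisor $\Delta$ of its reduced norm satisfies
\[
\Delta+z=z'+\ta\Delta .
\]
Call a point of $X(\Omega)$ {\it transcendental} if it lies over the generic point of $X$. The $\tau$-orbits of such points are infinite. Let $\Delta_0\ge0$ be the transcendental part of $\Delta$. Taking degrees on the orbit of $z'$ shows that $z={}^{\tau^j}z'$ for some $j\in\bZ$. The equation $\Delta_0-\ta\Delta_0=z'-z$ has a unique transcendental solution. It is effective only if $j\ge0$, and then
\[
\Delta_0=z'+\ta z'+\dots+{}^{\tau^{j-1}}z' .
\]
We have $\gamma t_j=t_j'\gamma^{\flat j}$, where $\gamma^{\flat j}$ denotes the $j$-fold twist. Both $t_j$ and $\gamma^{\flat j}$ are invertible along $\Delta_0$. Therefore $(t_j')^{-1}\gamma:E\to\sigma^jE'$ is an isomorphism at every transcendental point. It identifies $E$ with $(\sigma^jE')g$, where $g_v=\alpha_v'^{-1}\gamma\alpha_v$. The class $gK_I$ does not depend on the trivializations $\alpha_v$ chosen to extend the level structure of $E$. The converse is clear.

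(b) The Frobenius of $\Omega[\epsilon]$ factors through $\Omega$, so $\cE^\flat$ and $\gamma^\flat$ remain constant. We have just seen that $\gamma$ is invertible at $z$. Hence $\gamma(\cE)$ equals $\cE'$ near $z$ and equals $t'\gamma^\flat(\cE^\flat)$ elsewhere. So it is a constant subsheaf of $\cE'(L)$, and $t$ is induced by $t'$. Level structures deform uniquely.\enddemo

\subsection{The Poisson formula}

Fix a rational differential $\omega\ne0$ on $X$. For $y,y'\in\bD$ put
\[
\langle y,y'\rangle=\sum_v\mathrm{Tr}_{k(v)/\Fq}\,\mathrm{Res}_v\big(\Trd(y_vy_v')\,\omega\big)\in\Fq .
\]
Let $\Phi\mapsto\widehat\Phi$ be the Fourier transform on $C_c^\infty(\bD)$ with respect to $\psi_0\langle\ ,\ \rangle$ and the self-dual measure $\vol^+$. We write $\Phi_n\in\cH$ for the restriction of $\Phi$ to $\{g\in G\mid n(g)=n\}$. It vanishes for $n\ll0$.

\begin{theorem}\label{poisson}
For all $\Phi\in C_c^\infty(\bD)$ and $n\in\bZ$ we have
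\[
\Phi_n-q^{dn}\,\big(\widehat\Phi_{-n}\big)^\vee\in\fN .
\]
\end{theorem}

\begin{theorem}\label{stickelberger}
Let $\Phi$ be $K_I$-biinvariant, and suppose that $\Phi(0)=\widehat\Phi(0)=0$. Then for $n\gg0$ the correspondence
\[
\sum_{j\ge0}T(\Phi_{n-j})\circ\sigma^j
\]
on $Y_I\times_kY_I$ is negligible.
\end{theorem}

Both theorems will be obtained from Proposition \ref{duality}. Fix $n$ and $m$. We consider two cases:
\begin{itemize}
\item[(i)] $B=M^{m-n}_{I,\eta}\times_\eta M^m_{I,\eta}$ and $r=d-1$;
\item[(ii)] $B=M_I^{m-n}\times_kM_I^m$ and $r=d$.
\end{itemize}
In both cases $\dim B=2r$. Let $E,E'$ be the two universal objects over $B$, and let $\mathrm{pr}:X\times B\to B$ be the projection. Put $\cF=\uHom_\cA(\cE,\cE')$, so that $\ta\cF=\uHom_\cA(\cE^\flat,\cE'^\flat)$. Consider the maps
\[
\cF\stackrel{a}{\longrightarrow}\uHom_\cA(\cE^\flat,\cE')\stackrel{b}{\longleftarrow}\ta\cF,
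\qquad a(\gamma)=\gamma t,\quad b(\delta)=t'\delta .
\]
In case (ii) let $\cG$ be the sheaf in the middle. In case (i) let $\cG$ be the sum of the images of $a$ and $b$.

We describe $\cG$ in case (i) near the common zero. After a finite extension of the ground field, Morita equivalence turns $t$ and $t'$ into maps of bundles of rank $d$. Locally they have the form $\diag(1,\dots,1,\varpi)$, where $\varpi$ is an equation of the zero. The image of $a$ (resp.\ $b$) consists of the matrices whose last column (resp.\ last row) is divisible by $\varpi$. So $\cG$ consists of the matrices whose $(d,d)$-entry is divisible by $\varpi$, and it is a vector bundle. Let $\bar t,\bar t'$ be the restrictions of $t,t'$ to the zero. Then
\begin{equation}\label{eq:coker}
\cG/a\cF=\uHom(\ker\bar t,\ \mathrm{im}\,\bar t'),\qquad
\cG/b\,\ta\cF=\uHom(\mathrm{im}\,\bar t,\ \mathrm{coker}\,\bar t').
\end{equation}
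In both cases, therefore, $a$ and $b$ are injective on the fibres of $\mathrm{pr}$, with cokernels of length $r$.

Choose $L$ so large that $H^1(\cF(L))=0$ on all fibres of $\mathrm{pr}$. This property persists when $I$ is enlarged. Put
\[
\cV=\mathrm{pr}_*\cF(L),\qquad\cW=\mathrm{pr}_*\cG(L),\qquad\Lambda=\widehat\cD(L).
\]
Then $\mathrm{pr}_*\ta\cF(L)=\cV^{(q)}$, and we obtain maps $a,b$ as in section \ref{sec:duality}. The scheme $Z=\wp^{-1}(0)$ classifies the homomorphisms $E\to E'$ with poles bounded by $L$. The rank $h$ of $\cV$ satisfies
\begin{equation}\label{eq:rank}
q^h=q^{dn}\vol^+(\Lambda).
\end{equation}
Indeed, $\deg\cF=\deg\cA+dn$ by \cite{Sp}, 3.2, so that $h=\chi(\cA(L))+dn$. The self-dual volume of a principal order of degree $d$ depends only on its index $e$, since its different is the $(e-1)$-st power of the radical. So $\vol^+(\Lambda)$ equals the volume of the corresponding lattice in $A\otimes\bA$. That volume is $q^{\chi(\cA(L))}$, because $(A\otimes\bA)/A$ has volume $1$.

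Now let $\xi\in\bD$, and let $\Phi^\xi$ be the function $y\mapsto\psi_0\langle\xi,y\rangle$ on $\Lambda$, extended by zero. Its Fourier transform is $\vol^+(\Lambda)\,1_{-\xi+\Lambda^\perp}$. Enlarge $I$ so that $\langle\xi,\cdot\rangle$ vanishes on $\Lambda(-I)$. The level structures give identifications
\[
\cG(L)|_{I\times B}\cong\cF(L)|_{I\times B}=(\Lambda/\Lambda(-I))\otimes_\Fq\cO_B ,
\]
under which $\gamma\mapsto t'\gamma^\flat t^{-1}$ becomes $1\otimes\Frob$. Restriction to $I\times B$ followed by $\langle\xi,\cdot\rangle$ therefore defines a map $\ell:\cW\to\cO_B$ which satisfies (\ref{eq:ell}). Let $\Theta^\xi$ be the resulting class in $\CH^r(B)$.

\begin{lemma}\label{twosides}
(a) Up to a negligible correspondence,
\[
\Theta^\xi=c_r(\cW/a\cV)+\vol(K_I)^{-1}\sum_jT(\Phi^\xi_{n-j})\circ\sigma^j .
\]
Here $j=0$ in case (i), and $j$ runs through all integers $\ge0$ in case (ii).

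\noi (b) A point of the zero scheme $Z'$ of $\ell$ determines a homomorphism $E'\to E$ which, in local trivializations extending the level structures, lies in $\xi+\Lambda^\perp\widehat\otimes\,\cO$. In case (i), $Z'$ is the scheme of all such homomorphisms.
\end{lemma}

{\em Proof.} (a) Since $a$ is injective on fibres, $Z$ is unramified over $B$. So the zero section is open and closed in $Z$. It contributes the excess class $c_r(\cW/a\cV)$.

Let $Z^*$ be its complement. Every component of $Z^*$ has dimension $\ge r$. By Lemma \ref{homs} (b), $Z^*$ is unramified over a dense open subset of the second factor, which is smooth of dimension $r$. Hence $Z^*$ is \'etale there, and its refined class is its fundamental class. Its fibres are described by Lemma \ref{homs} (a), with $j+n(g)=n$. In case (i) the two zeros agree, so $j=0$. At the point $(j,g)$ the function $\ell a$ has the value $\langle\xi,g\rangle$.

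(b) Write $\cF^*=\cF^\vee\otimes\Omega_X$, and similarly $\cG^*$. By means of $\Trd$ and $\omega$ we regard rational sections of $\cF^*$ as rational maps $\cE'\to\cE$, and those of $\cG^*$ as rational maps $\cE'\to\cE^\flat$. In local trivializations, $\cF^*(-L)$ is $\Lambda^\perp\widehat\otimes\,\cO$. The transposes of $a$ and $b$ are $\delta\mapsto t\delta$ and $\delta\mapsto\delta t'$.

By Serre duality the sheaves $\cF^*(-L)$, $\ta\cF^*(-L)$ and $\cG^*(-L)$ have no non-zero sections after any base change, and $R^1\mathrm{pr}_*\cG^*(-L)=\cW^\vee$. The element $\xi$ defines a polar part along $I$, that is, a section of $\cG^*(I-L)/\cG^*(-L)$. Its boundary in $\cW^\vee$ is $\pm\ell$. So $S\to B$ factors through $Z'$ if and only if $\xi$ is the polar part of a section $\delta$ of $\cG^*(I-L)$ over $X\times S$. Such a $\delta$ is unique.

Put $\gamma'=t\delta$. Then $\delta t'$ and $\gamma'^\flat$ are sections of $\ta\cF^*(I-L)$ with the same polar part, so they are equal. This says that $\gamma't'=t\gamma'^\flat$. In case (i), $\cG^*$ is the intersection of $\cF^*$ and $\ta\cF^*$. Hence every homomorphism $\gamma'$ of the stated kind comes from such a $\delta$.\enddemo

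{\em Proof of Theorem \ref{poisson}.} Only finitely many $m$ have to be considered. Choose $L$ as above for all of them, and so large that $\Lambda$ contains the support of $\Phi$. Then $\Phi$ is a finite linear combination of functions $\Phi^\xi$, so we may take $\Phi=\Phi^\xi$. We use case (i).

The bundles (\ref{eq:coker}) are external tensor products, so they are trivial on a product of dense open sets. Hence $c_r(\cW/a\cV)$ and $c_r(\cW/b\cV^{(q)})$ are negligible. By Lemma \ref{twosides} (a), $T(\Phi_n)$ agrees with $\vol(K_I)\,\Theta^\xi$ up to a negligible correspondence.

Suppose first that $\xi\notin\Lambda^\perp$. Then the homomorphisms classified by $Z'$ are non-zero. By Lemma \ref{homs}, with the factors exchanged, $Z'$ is unramified over the first factor. Its components have dimension $\ge r$, so it is \'etale over that factor. Moreover $\vol(K_I)[Z']$ is the transpose of $T((1_{\xi+\Lambda^\perp})_{-n})$. Here we may replace $\xi$ by $-\xi$, since $-1\in F^*$ acts trivially. As $r$ is even, the theorem follows from Proposition \ref{duality} (c) and (\ref{eq:rank}).

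Now suppose that $\xi\in\Lambda^\perp$. Then $\ell=0$, and $\Theta^\xi$ is negligible by Proposition \ref{duality} (b). On the other hand $\widehat\Phi_{-n}=0$. Indeed, an element $g\in\Lambda^\perp\cap G$ with $n(g)=-n$ would give a non-zero section of $\cF^*(-L)$ over the point $(E,Eg)$ of $B$.\enddemo

{\em Proof of Theorem \ref{stickelberger}.} Choose $L_0$ such that $\widehat\Phi$ is supported in $\widehat\cD(L_0)$, and let $n>d\deg L_0$. We use case (ii), with $L$ chosen as in the previous proof. Write $\Phi=\sum c_\xi\Phi^\xi$, where $\xi$ runs through the cosets modulo $\Lambda^\perp$ for which $\widehat\Phi(-\xi)\ne0$. By Lemma \ref{negl} (a) we may enlarge $I$.

For each of these $\xi$ we have $\xi\notin\Lambda^\perp$ and $\xi+\Lambda^\perp\subseteq\widehat\cD(L_0)$. By Lemma \ref{twosides} (b), a point of $Z'$ would give a non-zero homomorphism $\cE'\to\cE(L_0)$. This is injective by the first step in the proof of Lemma \ref{homs}. Comparing degrees gives $dn\le d^2\deg L_0$, a contradiction. Thus $\Theta^\xi=0$ by Proposition \ref{duality} (a).

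Now add up the formulas of Lemma \ref{twosides} (a) with the coefficients $c_\xi$. The Chern class occurs with coefficient $\sum c_\xi=\Phi(0)=0$.\enddemo

\subsection{The congruence relation}

Let $\bT$ be the spherical Hecke algebra outside $I$, with rational coefficients. We regard it as a central subalgebra of $\cH_I$ with the same unit. Let $x\notin I$ be a closed point. Let $T_i\in\bT$ be the characteristic function of the double coset of $\diag(\varpi_x,\dots,\varpi_x,1,\dots,1)\in\GL_d(F_x)$, where $\varpi_x$ occurs $i$ times. Put
\[
\bT_x=\bQ[T_1,\dots,T_d],\qquad
H_x(u)=\sum_{i=0}^d(-1)^iq_x^{i(i-1)/2}\,T_i\,u^{d-i},\qquad \sigma_x=\sigma^{\deg x}.
\]
The following is the congruence relation of Eichler--Shimura type, in the form in which we need it.

\begin{proposition}\label{congruence}
Suppose that $P\in\bQ[u]$ lies in the ideal of $\bT_x[u]$ generated by $H_x$ and $\bT_x\cap\fN$. Then $P(\sigma_x)$ is negligible on every fibre of $Y_I\to X\otimes k$ above $x$.
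\end{proposition}

{\em Proof.} Let $R$ be a valuation ring of an algebraically closed field, dominating the local ring of the given point of $X\otimes k$. We take its residue field large enough to contain the function fields of the fibre. The scheme $x\times\Spec R$ consists of $\deg x$ copies of $\Spec R$, exactly one of which meets the zero. Restrict a point $E\in Y_I(R)$ to that copy and apply Morita equivalence. This gives a free $R$-module $N$ of rank $d$. The iterate $t_{\deg x}$ induces a $q_x$-linear endomorphism $\tau$ of $N$, which has corank $1$ on the reduction $\bar N$. Call the reduction $\bar E$ {\it ordinary} if, in the decomposition $\bar N=\bar N^{\rm et}\oplus\bar N^0$ into bijective and nilpotent parts, $\bar N^0$ has rank $1$.

We first show that the generic points of the fibre are ordinary. The non-ordinary locus is the closed subscheme on which the line $\ker(\bar N^{(q_x)}\to\bar N)$ lies in the hyperplane $(\mathrm{im}\,\tau)^{(q_x)}$. In a first order deformation, $\cE^\flat$ and this hyperplane remain constant. The line, however, can be moved arbitrarily. Indeed, any deformation of it defines an upper modification of the constant sheaf $\cE^\flat$ at the zero, and hence a deformation of $\bar E$. So the non-ordinary locus has proper tangent spaces at all its points and is nowhere dense.

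Let $\bar E$ be ordinary. The linear forms $\lambda:N\to R$ with $\lambda\circ\tau=\lambda^{q_x}$ form a $d$-dimensional space $C_N$ over $\mathbb F_{q_x}$. They are the points of a finite flat group scheme over $R$, and the kernel of reduction is a line $C_0\subset C_N$. The points of $T_i(E)$ are the modifications of $E$ along the $\tau$-stable direct summands $C^\perp\subseteq N$, where $C$ runs through the subspaces of $C_N$ of dimension $i$. In particular they extend over $R$.

The same flatness, applied to $N/C^\perp$, shows that the \'etale part of its reduction has solution space $\bar C$, the reduction of $C$. There are two possibilities.
\begin{itemize}
\item If $C\cap C_0=0$, then $C^\perp$ reduces to $\bar C^\perp$. Each $\bar C$ of dimension $i$ arises from $q_x^i$ subspaces $C$.
\item If $C\supseteq C_0$, then $C^\perp$ reduces to $\bar C^\perp\cap\bar N^{\rm et}$. The modification along this subspace is $\sigma_x$ applied to the modification along $\bar C^\perp$. Each $\bar C$ of dimension $i-1$ arises once.
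\end{itemize}
Let $A_i(\bar E)$ be the sum of the modifications along all $\bar C^\perp$ with $\dim\bar C=i$, so that $A_{-1}=A_d=0$. These modifications are again ordinary, and $A_i$ commutes with $\sigma_x$. We have shown that reduction intertwines $T_i$ with
\[
\bar T_i=q_x^iA_i+\sigma_xA_{i-1}.
\]
Every ordinary point lifts to $R$, by smoothness. Hence $\bT_x[u]$ acts on the span of the ordinary points, with $T_i$ acting as $\bar T_i$ and $u$ as $\sigma_x$. In the sum defining $H_x$ consecutive terms cancel, so $H_x$ acts as zero.

Consequently $P(\sigma_x)=\sum_j\sigma_x^j\bar f_j$ on generic points, for certain $f_j\in\bT_x\cap\fN$. On generic points $\bar f_j$ is the specialization of the cycle $T(f_j)$. Now apply Lemma \ref{negl}.\enddemo

\section{The case of rank three}\label{sec:three}

From now on $d=3$.

\subsection{Automorphy}

We use two local facts. Let $\Pi_v$ be an irreducible admissible representation of $D_v^*$.

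\smallskip\noi (L1) (\cite{GJ}, Theorem 3.3.) For matrix coefficients $c_v$ of $\Pi_v$, the integrals
\[
Z(s,\Phi_v,c_v)=\int_{D_v^*}\Phi_v(g)\,c_v(g)\,|\Nrd g|^{s+1}dg
\]
span $L(s,\Pi_v)\,\bC[q_v^{\pm s}]$, and they equal $L(s,\Pi_v)$ for unramified data. They satisfy
\[
\frac{Z(1-s,\widehat\Phi_v,c_v^\vee)}{L(1-s,\widetilde\Pi_v)}=\varepsilon(s,\Pi_v)\,\frac{Z(s,\Phi_v,c_v)}{L(s,\Pi_v)} .
\]

\noi (L2) (The local Jacquet--Langlands correspondence \cite{Ba}; for degree three see also \cite{JPS1}, \S14.) If $D_v$ is a division algebra, there is an irreducible representation $\Pi_v'$ of $\GL_3(F_v)$ with the same central character as $\Pi_v$ and the following property. All twists of $\Pi_v$ and $\Pi_v'$ by characters, as well as their contragredients, have the same $L$- and $\varepsilon$-factors.

\smallskip\noi The signs which usually occur in (L1) and (L2) are trivial, since $3$ is odd.

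\begin{theorem}\label{automorphy}
Let $\Pi$ be an irreducible smooth complex representation of $G$ which is annihilated by $\fN$, with $\Pi^{K_I}\ne0$. Then there is a cuspidal automorphic representation $\pi$ of $\GL_3(\bA)$, with central character of finite order, such that $\pi_v\cong\Pi_v$ for all $v\notin I$.
\end{theorem}

{\em Proof.} By Schur's lemma $\bT$ acts on $\Pi^{K_I}$ by scalars. Irreducible smooth representations of the local groups are admissible. So $\Pi$ is admissible and is a restricted tensor product $\bigotimes\Pi_v$. The group $F^*\zeta^\bZ$ acts trivially on the tower, and hence on $\cH/\fN$ and on $\Pi$. Thus the central character of $\Pi$ is an idele class character of finite order.

Let $c=\prod c_v$ be a matrix coefficient and let $\Phi=\prod\Phi_v$. Then
\[
\prod_vZ(s,\Phi_v,c_v)=\sum_nq^{-n(s+1)}\int_G\Phi_n\,c
\]
as formal Laurent series in $q^{-s}$. Similarly
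\[
\prod_vZ(1-s,\widehat\Phi_v,c_v^\vee)=\sum_nq^{-n(s+1)}\,q^{3n}\int_G(\widehat\Phi_{-n})^\vee\,c
\]
as formal Laurent series in $q^s$. By Theorem \ref{poisson} the two series agree term by term. So both are Laurent polynomials, and they are equal.

By (L1) we can form a finite linear combination of such data for which the first series is the formal Euler product $L(s,\Pi)$. It follows that $L(s,\Pi)$ and $L(s,\widetilde\Pi)$ are polynomials in $q^{-s}$, and that
\[
L(s,\Pi)=\varepsilon(s,\Pi)\,L(1-s,\widetilde\Pi).
\]
By Lemma \ref{ideal} the same holds for the twist of $\Pi$ by any idele class character $\chi$ with $\chi(\zeta)=1$. A shift in $s$ removes the condition on $\chi(\zeta)$.

Put $\Pi_v'=\Pi_v$ if $D_v$ is split, and define $\Pi'_v$ by (L2) otherwise. Then $\bigotimes\Pi_v'$ satisfies the hypotheses of Proposition \ref{converse} of the appendix.\enddemo

We call the representations $\pi$ obtained in this way {\it relevant} for the level $I$. Let $\lambda_\pi:\bT\to\bC$ be the character by which $\bT$ acts on $\pi$. It vanishes on $\bT\cap\fN$. Its values are algebraic, since the cusp forms with given level and given central character of finite order form a finite-dimensional space defined over $\overline\bQ$. By Lafforgue's theorem (\cite{La}, Th\'eor\`eme VI.10), $\pi$ is tempered at all places, and the zeros of $L(s,\pi)$ lie on the line $\mathrm{Re}\,s=\frac12$.

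\begin{corollary}\label{integral}
Let $\bT_0\subseteq\bT$ be a finitely generated subalgebra, and let $H\in\bT_0[u]$ be monic. The ideal of $\bT_0[u]$ generated by $H$ and $\bT_0\cap\fN$ contains a monic polynomial $P\in\bQ[u]$ such that every root of $P$ is a root of $\lambda_\pi(H)$ for some relevant $\pi$.
\end{corollary}

{\em Proof.} We work with rational coefficients. The ring $R=\bT_0/(\bT_0\cap\fN)$ is a central subring of $C=\cH_I/(\cH_I\cap\fN)$. Let $\mathfrak p$ be a minimal prime of $R$, and let $\lambda:R\to\bC$ be any homomorphism with kernel $\mathfrak p$. We have $C_{\mathfrak p}\ne0$, and $\mathfrak pR_{\mathfrak p}$ is nilpotent. Hence $C\otimes_{R,\lambda}\bC\ne0$.

A simple module over this algebra has the form $\Pi^{K_I}$ for an irreducible smooth representation $\Pi$ of $G$. The subrepresentation $\fN\Pi$ has no non-zero $K_I$-invariants, so it is zero. By Theorem \ref{automorphy}, $\lambda$ is the restriction of some $\lambda_\pi$. In particular $R/\mathfrak p$ is a number field.

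It follows that $R$ is finite-dimensional and that all its complex characters come from relevant representations. Take for $P$ the characteristic polynomial of $u$ acting on the $\bQ$-vector space $R[u]/(H)$.\enddemo

\subsection{Equations for Frobenius}

\begin{theorem}\label{frobenius}
We regard $Y_I$ and its fibres as varieties over $\Fq$.

\noi (a) Let $x\notin I$ be a closed point of $X$. There is a monic $P\in\bQ[u]$, all of whose roots have absolute value $q$, such that $P(\Frob)$ is negligible on the fibre of $Y_I$ over $x$.

\noi (b) There is a monic $P\in\bQ[u]$, none of whose roots has absolute value $q^2$, such that $P(\Frob)$ is negligible on $Y_I$.
\end{theorem}

{\em Proof.} (a) Let $\pi$ be relevant, with Satake parameters $z_1,z_2,z_3$ at $x$. Then $\lambda_\pi(H_x)=\prod_i(u-q_xz_i)$ and $|z_i|=1$. By Corollary \ref{integral} and Proposition \ref{congruence}, there is a polynomial $P_0=\prod(u-\beta)$ in $\bQ[u]$, with all $|\beta|=q_x$, such that $P_0(\sigma_x)$ is negligible. Every multiple of $P_0$ has the same property, by Lemma \ref{negl} (a). With $e$ as in Lemma \ref{sigma}, we may therefore take $P=\prod(u^{e\deg x}-\beta^e)$. The change of ground field is harmless, since a product over a finite extension of $\Fq$ is open and closed in the product over $\Fq$.

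(b) Choose a closed point $w\notin I$ and define $\Phi=\prod\Phi_v$ as follows. For $v\in I$, let $\Phi_v$ be the characteristic function of the $v$-component of $K_I$. Put
\[
\Phi_w=1_{\cD_w}-q_w^9\,1_{\varpi_w\cD_w},
\]
and put $\Phi_v=1_{\cD_v}$ for all other $v$. Then $\Phi(0)=\widehat\Phi(0)=0$. The elements $S_j=\vol(K_I)^{-1}\Phi_j$ lie in $\bT$, with $S_0=1$ and $S_j=0$ for $j<0$. By Theorem \ref{poisson}, $S_j\in\fN$ for $j\gg0$.

Choose $n$ so large that Theorem \ref{stickelberger} applies and that $S_j\in\fN$ for all $j>n$. Put $H(u)=\sum_{j=0}^nS_{n-j}u^j$. Let $\pi$ be relevant, with central character $\omega_\pi$. Then
\[
\sum_{j=0}^n\lambda_\pi(S_j)\,q^{-j(s+1)}
=\Big(1-\omega_\pi(\varpi_w)\,q_w^{6-3s}\Big)\,L(s,\pi)\prod_{v\in I}L(s,\pi_v)^{-1}.
\]
The zeros of the right-hand side satisfy $\mathrm{Re}\,s=2$ or $\mathrm{Re}\,s\le\frac12$. So every root of $\lambda_\pi(H)$ has absolute value $q^3$ or at most $q^{3/2}$.

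Consider the elements $\sum f_ju^j\in\bT[u]$ for which $\sum T(f_j)\circ\sigma^j$ is negligible on $Y_I\times_kY_I$. By Lemma \ref{negl} (a) they form an ideal. This ideal contains $H$, by Theorem \ref{stickelberger}. It also contains $\bT\cap\fN$. Indeed, a rational equivalence on the generic fibre spreads out to $Y'\times_{X\otimes k}Y'$ for some dense open $Y'\subseteq Y_I$, and this is a closed subscheme of $Y'\times_kY'$. So the ideal contains the polynomial $P_0=\prod(u-\beta)$ given by Corollary \ref{integral}. Take $P=\prod(u^e-\beta^e)$.\enddemo

\subsection{Application to $K$-groups and Chow groups}

In this subsection Chow groups have integral coefficients. Recall that for a smooth variety $V$ over $\Fq$ we have
\[
K_m(V)_\bQ=\bigoplus_wH^{2w-m}(V,\bQ(w)),
\]
and that $\Frob^*$ acts as $q^w$ on $H^j(V,\bQ(w))$ and on $\CH^w(V)$ (see \cite{So}). We say that a connected variety $V$ is {\it dominated} by a variety $Y$ of the same dimension if there is a dominant rational map from a component of $Y$ to $V$.

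\begin{lemma}\label{factor}
Let $V$ be a smooth projective variety of dimension $n\le3$ over $\Fq$ which is dominated by $Y$. Suppose that $P(\Frob)$ is negligible on $Y$. Then there exist an integer $N\ne0$, a smooth projective variety $D$ of dimension $n-1$, a morphism $i:D\to V$, and integral $n$-cycles $\Gamma_1$ on $D\times V$ and $\Gamma_2$ on $V\times D$, such that
\[
N\,P(q^w)\,y=\Gamma_{1*}(i^*y)+i_*(\Gamma_{2*}y)
\]
for every $y$ in $H^j(V,\bQ(w))$ or in $\CH^w(V)$.
\end{lemma}

{\em Proof.} The direct image of $P(\Frob)$ under a dominant map is a non-zero multiple of $P(\Frob)$. So $P(\Frob)$ is negligible on $V$. By the localization sequence, it is rationally equivalent to a cycle supported on $(D_0\times V)\cup(V\times D_0)$ for some divisor $D_0$. Let $D$ be a resolution of $D_0$. After clearing denominators we get
\[
N\,P(\Frob)=(i\times1)_*\Gamma_1+(1\times i)_*\Gamma_2
\]
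in the integral Chow group. Now let both sides act from the first factor to the second.\enddemo

Every good fibre of $\Ell^\infty_{\cA,I}$, for an arbitrary effective divisor $I$, is covered by a fibre as in Theorem \ref{frobenius} (a) for a larger level. The same holds for the total space. So in the following statements $I$ is arbitrary.

\begin{theorem}\label{parshin}
Let $\Sigma$ be a smooth projective surface over $\Fq$ which is dominated by a good fibre of $\Ell^\infty_{\cA,I}$. Then $K_m(\Sigma)$ is torsion for all $m>0$. The group $K_m$ of the function field of $\Sigma$ is torsion for all $m>2$.
\end{theorem}

{\em Proof.} Take $P$ as in Theorem \ref{frobenius} (a). Let $y\in H^{2w-m}(\Sigma,\bQ(w))$ with $m>0$. In Lemma \ref{factor} the variety $D$ is a curve, and both $i^*y$ and $\Gamma_{2*}y$ lie in $K_m(D)_\bQ$. This group is zero by \cite{Ha}. If $w\ne1$ then $P(q^w)\ne0$, so $y=0$. If $w=1$, the only group in question is $\Gamma(\Sigma,\cO^*)\otimes\bQ=0$.

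For any curve $C\subset\Sigma$, the groups $K_j'(C)$ are torsion for $j\ge2$, by \cite{Ha} and localization. The second assertion follows from the exact sequence $K_m(\Sigma)\to K_m(\Sigma-C)\to K'_{m-1}(C)$ by passing to the limit over $C$.\enddemo

\begin{theorem}\label{bass}
Let $V$ be a smooth projective threefold over $\Fq$. Suppose that $V$ is dominated by $\Ell^\infty_{\cA,I}$, or by the product of a good fibre with a curve. Then the Chow groups of $V$ and the group $K_0(V)$ are finitely generated. Every numerically trivial class in $\CH^*(V)$ is torsion.
\end{theorem}

{\em Proof.} We first find $P$ with $P(q^2)\ne0$ such that $P(\Frob)$ is negligible on the dominating variety. In the first case this is Theorem \ref{frobenius} (b).

In the second case let $P_1$ be given by Theorem \ref{frobenius} (a). Let $P_2$ be the characteristic polynomial of Frobenius on $H^1$ of the smooth projective model of the curve. By Weil, $P_2(\Frob)$ is negligible on the curve. Let $u_1$ and $u_2$ stand for the Frobenius maps of the two factors. Then every element of the ideal $(P_1(u_1),P_2(u_2))$ of $\bQ[u_1,u_2]$ gives a negligible correspondence on the product. We take for $P$ the characteristic polynomial of $u_1u_2$ on the quotient by this ideal. Its roots have absolute value $q^{3/2}$.

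On any smooth projective variety over $\Fq$, the groups of divisor classes and of zero-cycle classes are finitely generated, and their numerically trivial elements are torsion (for zero-cycles see \cite{KS}). So it remains to treat $\CH^2(V)$. By Lemma \ref{factor}, multiplication by some non-zero integer on $\CH^2(V)$ factors through
\[
(i^*,\Gamma_{2*}):\CH^2(V)\longrightarrow\CH_0(D)\oplus\Pic(D),
\]
where $D$ is a surface. This map preserves numerical triviality, so numerically trivial classes are torsion. Its target is finitely generated, and the torsion subgroup of $\CH^2(V)$ is finite by \cite{CSS}. Hence $\CH^2(V)$ is finitely generated. Finally, $K_0(V)$ has a finite filtration whose graded pieces are quotients of the Chow groups.\enddemo

\begin{corollary}\label{bloch}
Let $F'$ be a global field containing $\Fq$, and let $\Sigma$ be a smooth projective geometrically connected surface over $F'$. Suppose that the function field of $\Sigma$ is that of a threefold as in Theorem \ref{bass}. Then $\CH_0(\Sigma)$ is finitely generated and the Albanese kernel of $\Sigma$ is finite.
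\end{corollary}

This applies to the smooth projective models of the components of the generic fibre of $\Ell^\infty_{\cA,I}$, over their fields of constants. It also applies to the surfaces of Theorem \ref{parshin} after base change to any global field.

\medskip
{\em Proof.} Let $C$ be the curve with function field $F'$. By \cite{CP}, $\Sigma$ is the generic fibre of a morphism $V\to C$ with $V$ smooth and projective over $\Fq$. The restriction map $\CH^2(V)\to\CH_0(\Sigma)$ is surjective, which gives the first assertion.

Let $y$ be a zero-cycle in the Albanese kernel, and let $\bar y$ be its closure in $V$. We must show that $\bar y$ lies in the span of the vertical curves in $\CH^2(V)_\bQ$. By Theorem \ref{bass} it suffices to prove that $\bar y\cdot\cL=0$ for every line bundle $\cL$ which has degree zero on all vertical curves. Such an $\cL$ is numerically trivial on $\Sigma$. After replacing it by a power, we may assume that it is algebraically trivial there.

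Intersection with $\cL$ defines a Weil height $\mathrm{ht}$ on the geometric points of $\Sigma$. Its additive extension to zero-cycles respects rational equivalence, because $\cL$ has degree zero on vertical curves. The N\'eron--Tate height attached to $\cL|_\Sigma$ is a homomorphism on the Albanese variety, and its pull-back differs from $\mathrm{ht}$ by a bounded function. The difference thus defines a homomorphism on classes of zero-cycles of degree $0$ which is bounded on differences of two points. Since $y$ is supported on a curve, all its multiples are represented by differences of effective cycles of bounded degree. So this homomorphism vanishes on $y$, and $\bar y\cdot\cL=\mathrm{ht}(y)=0$.\enddemo

\begin{remarks}
\rm (a) In Theorem \ref{parshin} the groups $K_m(\Sigma)$ are in fact finite for $m\ge2$. This follows by combining the theorem with \cite{GKR}, Corollary 7.10.

\noi (b) The proofs do not use the Tate conjecture for these surfaces, nor the finite-dimensionality of their motives. They do not establish either of these statements.

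\noi (c) We do not obtain the analogous results for $d>3$. Section \ref{sec:hecke} applies to every odd prime $d$, but it controls only twists by characters. The converse theorem of the appendix is special to $\GL_3$.
\end{remarks}

\section{Appendix}

\subsection{The converse theorem for formal Euler products}

The following result is due to Jacquet, Piatetski-Shapiro and Shalika (\cite{JPS1}, \S13) when the Euler products converge in a half plane. We go through their argument in order to show that, over a function field, convergence is not needed. Let $\psi$ be the additive character of $\bA/F$ defined by $\psi_0$ and $\omega$.

\begin{proposition}\label{converse}
Let $\Pi=\bigotimes\Pi_v$ be an irreducible admissible representation of $\GL_3(\bA)$ whose central character is trivial on $F^*$. Suppose that, for every idele class character $\chi$, the formal Euler products $L(s,\Pi\otimes\chi)$ and $L(s,\widetilde\Pi\otimes\chi^{-1})$ are polynomials in $q^{-s}$ and satisfy
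\[
L(s,\Pi\otimes\chi)=\varepsilon(s,\Pi\otimes\chi)\,L(1-s,\widetilde\Pi\otimes\chi^{-1}).
\]
Then there is a cuspidal automorphic representation $\pi$ with the same central character such that $\pi_v\cong\Pi_v$ whenever $\Pi_v$ is unramified.
\end{proposition}

We write $n_{ij}(y)$ for the elementary matrices, $s_1,s_2$ for the permutation matrices of $(12)$ and $(23)$, and $w_0=s_2s_1s_2$. We need the following local theory (\cite{JS}; \cite{JPS2}, \S\S2, 5 and 9; see also \cite{CPS}).

The standard module with Langlands quotient $\Pi_v$ is isomorphic to a space of Whittaker functions $W_v$, satisfying $W_v(ng)=\psi_v(n_{12}+n_{23})W_v(g)$ for upper unipotent $n$. Put $\widetilde W_v(g)=W_v(w_0\,{}^tg^{-1})$ and
\begin{align*}
\Psi_v&=\int W_v(\diag(b,1,1))\,\chi_v(b)\,|b|^{s-1}\,d^*b,\\
\widetilde\Psi_v&=\iint\widetilde W_v\big(\diag(b,1,1)\,n_{21}(y)\,s_2\big)\,\chi_v^{-1}(b)\,|b|^{-s}\,dy\,d^*b .
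\end{align*}
The second integrand is supported on a compact set of $y$ which is independent of $b$, and which is $\cO_v$ for unramified data. We have
\begin{equation}\label{eq:local}
\frac{\widetilde\Psi_v}{L(1-s,\widetilde\Pi_v\otimes\chi_v^{-1})}
=\varepsilon(s,\Pi_v\otimes\chi_v)\,\frac{\Psi_v}{L(s,\Pi_v\otimes\chi_v)},
\end{equation}
with the same local factors as in (L1). Both quotients are Laurent polynomials, and they are equal to $1$ for unramified data.

\medskip
{\em Proof of Proposition \ref{converse}.} Let $W=\prod W_v$, where $W_v$ is the normalized spherical vector for almost all $v$. Let $N_2\subset\GL_2$ be the upper unipotent subgroup. Put
\[
\varphi_1(g)=\sum_\gamma W(\diag(\gamma,1)g),\qquad
\varphi_2(g)=\sum_\gamma W(\diag(1,\gamma)g),
\]
where $\gamma$ runs through $N_2(F)\backslash\GL_2(F)$.

These sums are locally finite. In the first, the support condition on Whittaker functions confines the bottom row and the determinant of $\gamma$ to compact subsets of $\bA^2$ and $\bA$, and these data determine the coset of $\gamma$. The second sum is treated in the same way using $\widetilde W$.

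The functions $\varphi_1$ and $\varphi_2$ are left invariant under the rational points of the upper parabolic subgroups of type $(2,1)$ and $(1,2)$ respectively. Their constant terms along the corresponding unipotent radicals vanish. We claim that $\varphi_1=\varphi_2$.

Both functions have the same constant term along $n_{13}$, namely $\sum W(\gamma g)$, where $\gamma$ runs through the rational diagonal matrices modulo the centre. Both are invariant under the rational Borel subgroup. This group permutes transitively the characters of the group $\{n_{13}(y)n_{23}(y')\mid y,y'\in\bA/F\}$ which are non-trivial in $y$. So it suffices to compare the Fourier coefficients for the character $\psi(y)$. They are
\[
\sum_{\alpha\in F^*}W(\diag(\alpha,1,1)s_1g)\quad\mbox{and}\quad
\sum_{\alpha\in F^*}\int_\bA W\big(\diag(1,1,\alpha)\,s_2\,n_{23}(y)\,g\big)\,dy .
\]
After translating $W$ we may take $g=s_1$. Since $s_2n_{23}(y)s_1=w_0n_{12}(y)s_2$, we then have to show that $f_1(1)=f_2(1)$, where
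\begin{align*}
f_1(b)&=\sum_{\alpha\in F^*}W(\diag(\alpha b,1,1)),\\
f_2(b)&=|b|\sum_{\alpha\in F^*}\int_\bA\widetilde W\big(\diag(\alpha b^{-1},1,1)\,n_{21}(y)\,s_2\big)\,dy .
\end{align*}
These are locally constant functions on $\bA^*/F^*$. The first vanishes for large $|b|$ and the second for small $|b|$.

Integrate them against $\chi(b)|b|^{s-1}$, one degree at a time. The results are the formal series $\prod\Psi_v$ in $q^{-s}$ and $\prod\widetilde\Psi_v$ in $q^s$. By (\ref{eq:local}) and the hypothesis, these are the same Laurent polynomial. The group of idele classes of degree $0$ is compact, so Fourier inversion gives $f_1=f_2$. This proves the claim.

The two parabolic subgroups generate $\GL_3(F)$, so $\varphi_1$ is a cusp form. Its Whittaker coefficient is $W$. Choose $W\ne0$ spherical at all places where $\Pi_v$ is unramified. Then $\varphi_1$ is a non-zero cusp form with the Hecke eigenvalues of $\Pi$ at these places. Any irreducible constituent $\pi$ of the representation generated by $\varphi_1$ has the required properties.\enddemo

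\end{document}
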